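# Sub-Riemannian geodesics need not be $C^1$, and existence of optimal controls has no Borel criterion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a Carnot group in which every closed nowhere dense subset of $[0,1]$ is the discontinuity set of the velocity of some length minimizer. Some pairs of points are joined by no $C^1$ minimizer, and some minimizers are not differentiable. This answers the $C^1$ regularity problem of sub-Riemannian geometry in the negative. The same encoding gives a nonconvex polynomial control problem for which the set of initial states admitting an optimal control is not Borel.

## 1. Introduction

Pedregal and Tiago [PT] seek checkable conditions for the existence of solutions of

$$\text{minimize }\int_0^1\sum_i c_i(x)\phi_i(u)\,ds,\qquad \dot x=\sum_i Q_i(x)\phi_i(u),\tag{1}$$

with controls in a compact set. Already for polynomial data there are two basic questions.

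* Without convexity, can existence be characterized?
* With strict convexity a measurable optimal control exists. Is there a continuous one?

The model case of the second question is the sub-Riemannian geodesic problem: minimize $\int|u|^2$ subject to $\dot x=\sum u_iX_i(x)$, with bracket-generating fields and fixed endpoints. Its solutions are the constant-speed length minimizers. Their regularity has been a central problem since Montgomery's discovery of abnormal minimizers [Mo].

### Previous results

Minimizers have no corners [HL] and have a line among their blow-ups at every point [MPV]. They are $C^1$ in rank two and step at most four [BCJPS], and in three-dimensional analytic structures [BFPR]. Sussmann [Su] proved that in analytic structures they are analytic on an open dense set of times.

Chitour, Jean, Monti, Rifford, Sacchelli, Sigalotti and Socionovo [C+] found a minimizer that is $C^2$ but not $C^3$. Rossi, Schiavoni Piazza and Socionovo [RSS] obtained interior singularities and branching, also in Carnot groups. Cavallucci, Le Donne and Nicolussi Golo [CLN] found a minimizer that is exactly $C^{1,1/2}$, and announced smaller Hölder exponents and arbitrary finite singular sets. All these curves are $C^1$. Both [RSS] and [CLN] record the $C^1$ question as open.

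For the first question, the classical convexity theory [Ce] and [PT] give sufficient conditions. In finite-dimensional polynomial optimization, attainment of the infimum is NP-hard [AZ], but it is decidable and semialgebraic in the data.

### New results

**Theorem A.** *There are a Carnot group $\mathbb G$ and a constant $c>0$ with the following property. For every nonempty closed nowhere dense set $F\subset[0,1]$ there is a constant-speed length minimizer $\Gamma:[0,1]\to\mathbb G$ such that:*

1. *$\Gamma$ is $C^1$ off $F$, and its control has essential oscillation at least $c$ in every neighbourhood of every point of $F$;*
2. *no constant-speed minimizer with the same endpoints is $C^1$.*

*Moreover, some constant-speed minimizer in $\mathbb G$ has no left derivative at an interior point.*

By Sussmann's theorem, the set of times near which a minimizer is not $C^1$ is closed and nowhere dense. Theorem A shows that there is no other restriction. In particular this set can have positive measure, so the countability of the singular set asserted in the preprint [Pr] fails. The rank and step of $\mathbb G$ are very large, and we do not settle the case of rank two.

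**Theorem B.** *There is a problem (1) with free final point, dynamics affine in $(x,u)$, controls in a cube, and running cost $1-u_1^2+\Pi(x)$, where $\Pi\ge0$ is a polynomial with integer coefficients, with the following property. Let $\Theta$ be the set of real $\theta$ for which an optimal control exists from the initial state $(\theta,0,\dots,0)$. Then $\Theta$ is not a Borel set, and $\Theta\cap\mathbb N$ is $\Sigma^1_1$-complete.*

Thus no algorithm decides existence, and no countable Boolean combination of semialgebraic conditions characterizes it.

### Idea of the proof of Theorem A

The minimizer has two components.

The first is a *clock*: a straight line carrying bumps of widths $2^{1-j}$ at arbitrary positions. Finitely many polynomial integral constraints force all these bumps to be present (Section 3).

The second is a straight line carrying one much smaller *turn* after each bump. The turns are rescaled copies of one curve, so the velocity varies by the same amount in each (Section 4).

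One more constraint forces the second component to have made its turn between one bump and the next (Section 5). A competitor can evade the constraints by running the clock backwards. If this costs energy $\mathcal E$, the resulting saving is $O(\mathcal E^{1+\beta})$ for some $\beta>0$, so it does not pay.

Squared constraints and the peak estimates for them come from Liu and Sussmann [LS]. Competitor-dependent calibrations and the use of primitives appear in [CLN]. Concatenating bumps within one algebraic differential equation is an idea of Rubel [Ru].

## 2. Two lemmas

Paths are absolutely continuous, with parameter $s$. We write $dx=\dot x\,ds$ and $|dx|=dx+2\,dx_-$. The *backward variation* of $x$ is $\int dx_-$.

A *triangular system* consists of a path $h$ in Euclidean space and finitely many further variables $q_i$, all starting at $0$, with

$$dq_i=\sum_l p_{il}(h,q_1,\dots,q_{i-1})\,dh_l$$

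for polynomials $p_{il}$. Its state is $(h,q)$. Length means the Euclidean length of $h$.

**Lemma 1.** *For every triangular system there is a Carnot group with the following property. If a path is shortest among those with its final state, then its horizontal lift is a length minimizer. Every minimizer with the same endpoints as this lift projects to a shortest path with the same final state.*

*Proof.* By the shuffle identity, a product of iterated integrals of $h$ is a linear combination of iterated integrals. By induction, each $q_i$ is a fixed linear combination of iterated integrals, all of order at most some $d$.

Take the free Carnot group of step $d$ over the Euclidean space of $h$. The horizontal lift of $h$ has the same length as $h$, and its endpoint records all iterated integrals of order at most $d$. So paths whose lifts have the same endpoint have the same final state. ∎

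**Lemma 2.** *For each $k\ge1$ there are $c,C>0$ as follows. Let $x$ have total variation at least $1$ and backward variation at most $\mu\in(0,c]$. Let vector-valued functions $f_0,\dots,f_k$ satisfy*

$$df_l=f_{l+1}\,dx\quad(l<k),\qquad |f_k|\le M,\qquad \int|f_0|^2dx=0 .$$

*Then $\max|f_0|\le CM\mu^k$.*

*Proof.* Let $|f_0|$ attain its maximum $M_0$ at $s_0$. Choose an interval $J\ni s_0$ with $\int_J|dx|=\ell:=A\mu$, where $A\ge4$ is fixed below and $c=1/A$. Then $x(J)$ has length at least $\ell-2\mu\ge\ell/2$.

Integrating $k$ times gives $|f_0-T(x)|\le M\ell^k$ on $J$, where

$$T(x)=\sum_{l<k}f_l(s_0)\frac{(x-x(s_0))^l}{l!}.$$

This does not require $x$ to be monotone. Equivalence of norms on polynomials of degree less than $k$ gives

$$\int_J|T(x)|^2|dx|\ge\int_{x(J)}|T|^2\ge c_k^2\,\ell M_0^2 .$$

On the other hand, $\int|f_0|^2|dx|=2\int|f_0|^2dx_-\le2\mu M_0^2$. Hence $c_kM_0\le\sqrt{2/A}\,M_0+M\ell^k$. Take $A$ large. ∎

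## 3. Trains of bumps

Fix an integer $K\ge1$, put

$$k=200K,\qquad n=8k+20,$$

and fix an integer $D\ge n$. In this section, constants $c,C$ and implied constants depend only on $K$ and $D$. In particular they are independent of a small parameter $\delta\in(0,1]$, which is chosen last.

A *jet path* is a path $(x,W)$, where $x$ is real, $W=(W_0,\dots,W_k)$ is a list of vectors, and $dW_l=W_{l+1}\,dx$ for $l<k$. Its length is that of $h=(x,\delta W_k)$. Its *excess* and *steep length* are

$$X=\int(|\dot h|-\dot x)\,ds,\qquad \lambda=\int_{\{\dot x\le|\dot h|/2\}}|\dot h|\,ds .$$

Both are nonnegative and additive over intervals, and $\int dx_-\le\lambda\le2X$. We write $\lambda_J$ for the steep length on an interval $J$.

### 3.1 The equations

The vector $W_0$ has two complex coordinates, and one real coordinate for each multi-index $\alpha\in\mathbb N_0^4$ with $|\alpha|\le D$. The coordinate with $\alpha=0$ is called $w$. Where $w\ne0$, define *hidden variables* by

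$$W_0=w\,\big((\xi_\alpha)_\alpha,\ \zeta,\ U\big).$$

The four $\xi_\alpha$ with $|\alpha|=1$ are called $y,r,a,b$, in this order. A prime denotes the formal derivative in $x$. Thus $(W_0/w)'=(wW_1-w'W_0)/w^2$, where $w'$ is a coordinate of $W_1$.

Put $\kappa=\pi/\log2$ and $\rho=r^4+2(1-r^2)y^2$. Consider the equations

$$y'=1,\qquad r'=0,\qquad a^2+y^2=r^2,\qquad b^2=r(1-r),\tag{2}$$

$$\xi_{\alpha+\beta}=\xi_\alpha\xi_\beta\quad(|\alpha+\beta|\le D),\qquad w=\xi_{(0,0,n,0)},\tag{3}$$

$$\rho\,\zeta'=4\mathrm i\kappa(1-r^2)y\,\zeta,\qquad \zeta-1=y(2y^2-r^2)\,U.\tag{4}$$

Multiply the difference of the two sides of each equation by $w^7$. This gives a vector-valued polynomial $P(W_0,W_1)$ that vanishes when $w=0$. It is essential that the exponent $7$ does not depend on $n$ or $D$.

For $j\ge0$ let $r_j=2^{-j}$. Define the *bump* $W_0=\omega_j(x)$ to be zero for $|x|\ge r_j$. For $|x|<r_j$ set

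$$y=x,\quad r=r_j,\quad a=\sqrt{r^2-y^2},\quad b=\sqrt{r(1-r)},\quad w=a^n,\quad\zeta=(\rho/r^2)^{\mathrm i\kappa},$$

and determine $\xi_\alpha$ and $U$ from (3) and (4). We have $\rho=r^4$ at $y=0$, and $\rho=r^2$ at $2y^2=r^2$. So $\zeta=1$ at these three points, and $U$ is analytic. All of (2)–(4) hold.

Write $w_j(x)=(r_j^2-x^2)_+^{n/2}$. Then

$$|\omega_j^{(l)}|\le C\sqrt{w_j}\qquad(0\le l\le2k+2).\tag{5}$$

Indeed, $\operatorname{Re}\rho>0$ on the strip $|\operatorname{Im}y|\le r^2/2$. So $\zeta$ is holomorphic and bounded there, and $|U|\le Cr^{-6}$ by the maximum principle. Cauchy's estimates and $a\le r\le1$ give $|\omega_j^{(l)}|\le Ca^{n-6-2l}\le Ca^{n/2}$. In particular $\omega_j\in C^{2k+2}(\mathbb R)$.

Let $S\subset\{1,2,\dots\}$. A *train of type $S$* is a jet path with $x$ increasing and

$$W_0=\sum_{j\in S}\omega_j(x-x_j),$$

where the intervals $(x_j-r_j,x_j+r_j)$ are disjoint and lie in the range of $x$. Its excess is

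$$X_S=\sum_{j\in S}e_j,\qquad e_j=\int\Big(\sqrt{1+\delta^2|\omega_j^{(k+1)}|^2}-1\Big)dx\le C\delta^2r_j^n .$$

Fix $C_0$, independent of $S$ and $\delta$, with $X_S\le C_0\delta^2$.

Along a train, the four integrals

$$\int|P|^2dx,\qquad\int|W|^2dx,\qquad\int w^2dx,\qquad\int w^4dx\tag{6}$$

depend only on $S$. They are bounded by $C$, and the first is zero. A jet path is *$S$-admissible* if $W=0$ at both ends, the net increase of $x$ is at least $1$, and the integrals (6) have these same values.

### 3.2 Stability of trains

A *copy of $\omega_j$ centred at $x_j$* is $\omega_j(\cdot-x_j)$, possibly with the signs of some real coordinates reversed. It has the same excess $e_j$.

**Proposition 3.** *There are $\mu_0,\delta>0$, with $2C_0\delta^2\le1/10$, such that the following holds for every $S$ and every $S$-admissible path with $X\le2C_0\delta^2$.*

**(i)** *$X\ge X_S+\lambda/8$.*

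**(ii)** *Let $\lambda<\mu\le\mu_0$, $\sigma=\mu^K$ and $\tau=\sigma^5$. Call $j\in S$ resolved if $r_j^n\ge\sigma$. For the resolved $j$ there are disjoint open time intervals $J_j$, and copies $\tilde\omega_j$ of $\omega_j$ centred at points $x_j$, such that:*

* *$|w|\le2\sigma$ outside $\bigcup J_j$;*
* *on $J_j$ we have $w>\tau^2$ and $|x-x_j|<r_j$, and $w$ and all $\xi_\alpha$ differ by $O(\tau^{10})$ from their values for $\tilde\omega_j(x)$;*
* *$w=\tau^2$ at both ends of $J_j$, with $x<x_j$ at the left end and $x>x_j$ at the right end.*

**(iii)** *If $\lambda=0$, the path contains an exact copy of $\omega_j$ for every $j\in S$.*

*Proof.* We take $\mu_0$ small, and then $\delta$ small. In particular $\lambda\le4C_0\delta^2<\mu_0$. Fix $\mu,\sigma,\tau$ as in (ii).

**Step 1: a priori bounds.** Put $\chi=|\dot h|-\dot x$. Then $\delta^2|\dot W_k|^2=\chi(\chi+2\dot x)$. On any interval with $\int|dx|=1/2$, the Cauchy–Schwarz inequality therefore gives

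$$\int|dW_k|\le(X+\sqrt X)/\delta\le C.$$

Let $M=\max|W|$. On such an interval containing a maximum point, $|W|\ge M/2-C$. By (6),

$$\tfrac12(M/2-C)_+^2\le\int|W|^2|dx|\le C+2\lambda M^2 .$$

Since $\lambda$ is small,

$$|W|\le C,\qquad\int|W|^2|dx|\le C.\tag{7}$$

The first $k-1$ formal derivatives of $P$ are polynomials in $W$, so they are bounded. Lemma 2 gives $|P|\le C\mu^{k-1}\le C\tau^{39}$. Thus, wherever $|w|\ge\tau^2$, equations (2)–(4) hold with errors $O(\tau^{25})$.

**Step 2: large excursions are bumps.** Call a component $J$ of $\{|w|>\tau^2\}$ *large* if $|w|\ge\tau$ somewhere on it. Fix a large component. At its ends $|w|=\tau^2$.

The last two equations of (2) show that $y,r,a,b$ have modulus at most $2$, and that $r$ is within $O(\tau^{25})$ of $[0,1]$. Since $dy=(1+O(\tau^{25}))\,dx$ and the backward variation is small, $\int_J|dx|\le C$. Hence there are constants $\bar x,\bar r$ such that, on $J$ and up to errors $O(\tau^{25})$,

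$$y=x-\bar x,\qquad r=\bar r,\qquad a^2=q(x):=\bar r^2-(x-\bar x)^2,\qquad \xi_\alpha=(y,r,a,b)^\alpha,\qquad w=a^n .$$

As $n$ is even, it follows that $w>0$, $a\neq0$ and $q\ge c\tau^{4/n}$ on $J$. Also $\bar r>0$ and $\bar r^n\ge\tau/2$.

At the ends of $J$ we have $q\le C\tau^{4/n}$, while $q\ge c\tau^{2/n}$ somewhere inside. Suppose $x\ge\bar x$ at the left end. Then $q\le C\tau^{4/n}+C\lambda$ throughout $J$. This is impossible, because $\lambda<\mu\ll\mu^{10K/n}=\tau^{2/n}$. So $x<\bar x$ at the left end, and similarly $x>\bar x$ at the right end. Since $q/\bar r^2\le C\tau^{2/n}$ at the ends, $y/r$ runs from near $-1$ to near $1$. In particular it takes the values $0$ and $1/\sqrt2$.

Let $\bar\rho(x)=\bar r^4+2(1-\bar r^2)(x-\bar x)^2$, which is at least $\tau$ on $J$. By (7), $|\zeta|,|U|\le C\tau^{-2}$ and $|\zeta'|\le C\tau^{-4}$. So (4) gives

$$\bar\rho\,\zeta'-\mathrm i\kappa\bar\rho'\zeta=O(\tau^{21}),$$

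and $\zeta\bar\rho^{-\mathrm i\kappa}$ is constant on $J$ up to $O(\tau^{20})$. At the two times just found, the second equation of (4) gives $\zeta=1+O(\tau^{25})$. Comparing these times yields $\bar r^{\,2\mathrm i\kappa}=1+O(\tau^{20})$. Therefore

$$\bar r=r_j+O(\tau^{20})\quad\text{for some }j\ge0 .$$

We call $j$ the *index* of $J$.

The sign of $a$ is constant on $J$. The same holds for $b$, unless $j=0$, in which case $b=O(\tau^{10})$. So there is a copy $\tilde\omega$ of $\omega_j$, centred at $\bar x$, whose $w$ and $\xi_\alpha$ agree with ours up to $O(\tau^{10})$. Its $\zeta$ agrees with ours up to $O(\tau^{19})$.

By (4), its $U$ agrees with ours up to $O(\tau^{15})$, unless $x-\bar x$ is within $\tau$ of $0$ or $\pm r_j/\sqrt2$. These exceptional times have $|dx|$-measure at most $6\tau+2\lambda_J$. Using (7), we get

$$\int_J|W_0-\tilde\omega(x)|\,|dx|\le C(\tau+\lambda_J).\tag{8}$$

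**Step 3: counting the bumps.** Let $c_p=\int_{-1}^1(1-u^2)^{pn/2}du$. A large component of index $j$ satisfies

$$\int_Jw^p\,dx=c_pr_j^{pn+1}+O(\tau^4)\qquad(p=2,4).$$

It contributes at least $c\tau^3$ to $\int w^2|dx|$. By (7) there are at most $C\tau^{-3}$ large components. Outside them $|w|<\tau$, so the rest of the path contributes $O(\tau^2)$ to $\int w^4dx$ and at least $-\tau^2\lambda$ to $\int w^2dx$.

Let $N_j$ be the number of large components of index $j$, and put $\Delta_j=N_j-\mathbf 1_S(j)\ge-1$. Admissibility gives

$$\Big|\sum_j\Delta_jr_j^{4n+1}\Big|\le C\tau,\qquad\sum_j\Delta_jr_j^{2n+1}\le C\tau .$$

Suppose that the least $j$ with $\Delta_j\ne0$ satisfies $r_j^n\ge\sigma$. Then $\tau/r_j^{4n+1}\le\sigma^{1-1/n}$ is small, so

$$\Big|\sum_{l\ge0}\Delta_{j+l}2^{-(4n+1)l}\Big|\le\tfrac12,\qquad\sum_{l\ge0}\Delta_{j+l}2^{-(2n+1)l}\le\tfrac12 .$$

If $\Delta_j\ge1$, the second inequality fails. If $\Delta_j=-1$, the first gives $\sum_{l\ge1}N_{j+l}2^{-(4n+1)l}\ge1/2$. The second sum is then at least $2^{2n-1}-2$, again a contradiction.

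So $N_j=\mathbf 1_S(j)$ whenever $r_j^n\ge\sigma$. For resolved $j$, let $J_j$ be the unique large component of index $j$. Everywhere else $|w|\le2\sigma$. This proves (ii).

**Step 4: calibration.** Fix a resolved $j$, and define functions of $x$ by

$$A=\big(1+\delta^2|\tilde\omega_j^{(k+1)}|^2\big)^{-1/2},\qquad B=A\,\tilde\omega_j^{(k+1)} .$$

The vector $(A,\delta B)$ has length one. For small $\delta$ it lies within $1/4$ of $(1,0)$, so $(A,\delta B)\cdot\dot h\le\frac34|\dot h|$ at steep times. Put $E_l=W_l-\tilde\omega_j^{(l)}(x)$. The excess on $J_j$ is then at least

$$\frac{\lambda_{J_j}}4+\int_{J_j}\big((A-1)\,dx+\delta^2B\cdot dW_k\big)
=\frac{\lambda_{J_j}}4+\int_{J_j}(A^{-1}-1)\,dx+\delta^2\int_{J_j}B\cdot dE_k .$$

By (5) and (ii), the first integral on the right is $e_j+O(\delta^2\tau^2)$. For the second, integrate by parts $k+1$ times:

$$\int_{J_j}B\cdot dE_k=\sum_{l=0}^k(-1)^l\big[B^{(l)}\cdot E_{k-l}\big]_{\partial J_j}+(-1)^{k+1}\int_{J_j}B^{(k+1)}\cdot E_0\,dx .$$

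The boundary terms are $O(\tau)$ by (5) and (7). The last integral is $O(\tau+\lambda_{J_j})$ by (8).

Outside the intervals $J_j$, the excess is at least half the steep length. There are $O(\log(1/\sigma))$ resolved indices, and the $e_j$ with $j$ unresolved sum to $O(\delta^2\sigma)$. Hence

$$X\ge X_S+\lambda/4-C\delta^2(\sigma+\lambda).$$

Since $\sigma\le\mu$, letting $\mu\downarrow\lambda$ proves (i) for small $\delta$.

If $\lambda=0$, the path is a graph over $x$. Let $\mu\to0$ in (8), along a sequence for which the centres converge and the signs are fixed. This proves (iii). ∎

## 4. Turns

Apply Section 3 with $K=1$, $D=n$ and $S=\{1\}$. Write $k_0,\delta_0$ for its parameters and $(x,V)$ for its jet paths, and put $g=(x,\delta_0V_{k_0})$.

Let $M_1,M_2,\dots$ be the finitely many monomials in $V$ that occur in the integrands (6). None is constant. Introduce variables $z=(z_i)$ by

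$$dz_i=M_i(V)\,dx.$$

Give $x$ weight $1$, and give each coordinate of $V_l$ weight $k_0+1-l$. Give $z_i$ weight $\nu_i=1+\operatorname{weight}(M_i)\ge2$. The dilation $q\mapsto\varepsilon\circ q$ multiplies coordinates of weight $\nu$ by $\varepsilon^\nu$. For $\varepsilon>0$ it maps paths of this system to paths of this system, and it multiplies length and excess by $\varepsilon$.

Fix an integer $m$ divisible by twice every weight. For $q=(V,z)$ put

$$\|q\|=\Big(\sum_\iota q_\iota^{\,m/\operatorname{weight}(q_\iota)}\Big)^{1/m},$$

where the sum is over real coordinates. We use the same notation for $V$ or $z$ alone. This function has the following properties.

* $\|q\|^m$ is a polynomial, $\|\varepsilon\circ q\|=|\varepsilon|\,\|q\|$, and $\|q+q'\|\le\|q\|+\|q'\|$.
* If $|q|=O(\mu^m)$ and $\mu\le1$, then $\|q\|=O(\mu^2)$.
* Along any path, and for any constant vector $T$,
$$\Big|\frac d{ds}\|(V,z-T)\|\Big|\le C|\dot g|.\tag{9}$$

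The last holds because a coordinate of weight $\nu$ has derivative bounded by $C\|(V,z-T)\|^{\nu-1}|\dot g|$.

The *unit turn* is the path $V_0=\omega_1(x)$, $-\frac12\le x\le\frac12$. Let $e\in(0,1)$ be its excess and $\gamma$ its increment in $z$. An *$\varepsilon$-turn* is its image under the dilation by $\varepsilon$. The unit tangent of $g$ varies by the same positive amount along every turn.

**Lemma 4.** *Let $\varepsilon>0$, and consider a path with increment $\Delta z$ in $z$.*

**(i)** *If $V=0$ at both ends and $\Delta z=\varepsilon\circ\gamma$, its excess is at least $\varepsilon e$. If equality holds, $g$ contains an $\varepsilon$-turn, up to translation and reflections of coordinates.*

**(ii)** *If $\|V\|\le\eta$ at both ends and $\|\Delta z-\varepsilon\circ\gamma\|\le\eta$, its excess is at least $\varepsilon e-C\eta$.*

*Proof.* (i) Dilate so that $\varepsilon=1$. Append a long forward segment along the $x$-axis, which changes neither $z$ nor the excess. The path is now $\{1\}$-admissible. Either its excess exceeds $2C_0\delta_0^2>e$, or Proposition 3(i) and (iii) apply.

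(ii) Let $\Lambda$ be the set of increments $\Delta z$ of paths with $V=0$ at both ends. By concatenation and reversal it is an additive group. It is also invariant under positive dilations.

For $z\in\Lambda$, a Vandermonde argument gives an integer combination of $1\circ z,\ 2\circ z,\dots$ equal to a nonzero multiple of any chosen homogeneous part of $z$. Dilation and reversal then give all real multiples of that part. So $\Lambda$ is a vector space with a homogeneous basis. Concatenating dilates of fixed paths for the basis vectors realizes any $z\in\Lambda$ by a path of length at most $C\|z\|$.

Now extend the given path at both ends so that $V=0$ there. By Hermite interpolation and dilation, this can be done with added length at most $C\eta$, and with a change of $\Delta z$ whose norm $\|\cdot\|$ is at most $C\eta$. The new increment and $\varepsilon\circ\gamma$ both lie in $\Lambda$. So a further arc of length at most $C\eta$ makes them equal. The added excess is at most twice the added length, and (i) applies. ∎

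## 5. Proof of Theorem A

### 5.1 The system

Apply Section 3 a second time, with $K=m$. From now on $k,n,\delta,C_0,e_j,c_2$ refer to this application, in which we take

$$N=4m(n+1),\qquad D=Nm.$$

Write its jet paths as $(t,W)$, with $h=(t,\delta W_k)$. This is the clock. Put $\varepsilon_j=r_j^N$.

Define vectors of polynomials $G,H$, indexed like $z$, by

$$G_i(r)=\frac{\gamma_i}{c_2}\,r^{N\nu_i-2n-1},\qquad H_i(y,r)=G_i(r)\int_{-r}^y(r^2-u^2)^n\,du .$$

Their degrees are at most $D$, and

$$H(-r_j,r_j)=0,\qquad H(r_j,r_j)=\varepsilon_j\circ\gamma .$$

For a polynomial $Q(y,r)$ of degree at most $D$, let $[Q]$ be the linear function of $W_0$ obtained by replacing each monomial $y^ir^l$ with the coordinate $w\,\xi_{(i,l,0,0)}$. On a bump, $[Q]=wQ(y,r)$.

Define a vector variable $Z$ and a function $f$ by

$$dZ=w\,[G]\,dt,\qquad f=|w|\,\big\|\big(V,\ z-Z+[H]/w\big)\big\|,$$

with $f=0$ when $w=0$. By homogeneity, $f$ is the norm of the vector with entries

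$$w\circ V\qquad\text{and}\qquad w^{\nu_i}(z_i-Z_i)+w^{\nu_i-1}[H_i].\tag{10}$$

So $f^m$ is a polynomial.

Our triangular system is driven by $(h,g)$. Its variables are $t$, $W$, the four integrals (6) of the clock, $x$, $V$, $z$, $Z$ and $\int f^m\,dt$. Let $\mathbb G$ be the Carnot group given by Lemma 1. From now on, constants depend only on this system.

### 5.2 The candidate paths

Let $j_0$ be a large constant and let $S\subset\{j:j\ge j_0\}$. Put

$$L_1=1+\sum_{j\in S}e_j,\qquad L_2=1+e\sum_{j\in S}\varepsilon_j,\qquad L=\sqrt{L_1^2+L_2^2}\le2 .$$

For each $j\in S$ choose a time interval in $[0,1]$, called *block $j$*, of length

$$\frac{2r_j+e_j}{L_1}+\frac{(1+e)\varepsilon_j}{L_2}\le Cr_j .$$

The blocks must have disjoint interiors but are otherwise arbitrary.

Let $h$ and $g$ move at the constant speeds $L_1$ and $L_2$. In block $j$, first $h$ runs through the bump $\omega_j$, and then $g$ runs through an $\varepsilon_j$-turn. At all other times they move forward along the $t$-axis and the $x$-axis respectively.

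Then $t(1)=x(1)=1$, the clock is a train of type $S$, and the total length is $L$. During bump $j$ we have $V=0$, and both $z$ and $Z-[H]/w$ equal the sum of $\varepsilon_i\circ\gamma$ over the earlier blocks. Hence $f\equiv0$, and the final state satisfies

$$V(1)=0,\qquad z(1)=Z(1),\qquad\int_0^1f^m\,dt=0.\tag{11}$$

**Proposition 5.** *If $j_0$ is large enough, every candidate is shortest among paths with its final state. In every constant-speed shortest path with that final state, $g$ has speed $L_2$ and contains an $\varepsilon_j$-turn, up to translation and reflections, for each $j\in S$.*

*Proof.* Let $(h,g)$ now be any path with the same final state and length at most $L$. Parametrize it at constant speed on $[0,1]$. All state variables are bounded by a constant.

**Step 1: the energy spent on the clock.** Let $\ell_h,\ell_g$ be the lengths of $h$ and $g$, and put

$$\mathcal E=\int_0^1|\dot h|^2ds-L_1^2.$$

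Then

$$1\le\ell_g^2\le\int_0^1|\dot g|^2ds\le L_2^2-\mathcal E.\tag{12}$$

In particular $\mathcal E\le C2^{-j_0}$. Since $\ell_h^2\le L_1^2+\mathcal E$, the clock has excess at most $2C_0\delta^2$ when $j_0$ is large. It is $S$-admissible, so Proposition 3 gives $\ell_h\ge L_1+\lambda/8$, where $\lambda$ is its steep length. Therefore

$$\mathcal E=\ell_h^2-L_1^2+\int(|\dot h|-\ell_h)^2ds\ \ge\ \frac\lambda4+\int(|\dot h|-\ell_h)^2ds.\tag{13}$$

Take any $\mu$ with $4\mathcal E<\mu\le\mu_1$, where $\mu_1\le\mu_0$ is a small constant. This range is nonempty when $j_0$ is large. By (13), $\lambda<\mu$.

If $\dot t<1/4$, then either $|\dot h|<1/2$, or the time is steep and $|\dot h|\ge1/2$. So (13) gives

$$\big|\{s:\dot t<1/4\}\big|\le4\mathcal E+2\lambda\le3\mu.\tag{14}$$

Apply Proposition 3(ii), with $\sigma=\mu^m$ and $\tau=\sigma^5$. Write $t_j$ for the centres.

**Step 2: the targets.** For resolved $j$, let $T_j$ be the value of $Z$ at the left end of $J_j$. On $J_j$,

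$$dZ=\big(\partial_yH(t-t_j,r_j)+O(\tau^{10})\big)\,dt,\qquad [H]/w=H(t-t_j,r_j)+O(\tau^{10}).$$

At the left and right ends of $J_j$, the vector $H(t-t_j,r_j)$ is within $O(\tau^4)$ of $0$ and of $\varepsilon_j\circ\gamma$ respectively. Consequently:

* $Z-[H]/w=T_j+O(\tau)$ on $J_j$;
* the increment of $Z$ across $J_j$ is $\varepsilon_j\circ\gamma+O(\tau)$;
* the total variation of $Z$ outside $\bigcup J_j$ is $O(\sigma)$, since $|w|\le2\sigma$ there.

Put $R_j(s)=\|(V(s),z(s)-T_j)\|$. The first of these facts, together with (10) and $\nu_i\ge2$, gives

$$f=wR_j+O(\mu^2)\ \text{ on }J_j,\qquad f=O(\mu^2)\ \text{ outside }\textstyle\bigcup J_j.\tag{15}$$

**Step 3: the targets are nearly met.** Let $M=\max f$. We claim that $M\le C\mu$.

If $M\ge\mu$, then by (15) the maximum is attained in some $J_j$. By (9), the function $wR_j$ is $C$-Lipschitz, and it is $O(\mu^2)$ at the ends of $J_j$. So $f\ge M/2$ on a time interval of length $cM$. By (11) and (14),

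$$0=\int f^mdt\ \ge\ \tfrac14(M/2)^m(cM-3\mu)-\mu M^m .$$

This proves the claim. It follows that

$$\int f^m|dt|=2\int f^m\,dt_-\le C\mu^{m+1}.$$

During $J_j$, the variable $t$ crosses the interval $|t-t_j|\le r_j/2$, on which $w\ge cr_j^n$. So there is a time $s_j\in J_j$ at which $w\ge cr_j^n$ and $f^m\le C\mu^{m+1}/r_j$. By (15),

$$R_j(s_j)\le C\mu^{1+1/m}\,r_j^{-n-1}.$$

Call $j\in S$ *principal* if $r_j^{n+1}\ge\mu^{1/(2m)}$. Principal indices are resolved, and there are $O(\log(1/\mu))$ of them. By the last estimate and the choice of $N$,

$$R_j(s_j)\le C\mu^{1+1/(2m)}\ \text{ for principal }j,\qquad\sum_{j\in S\text{ not principal}}\varepsilon_j\le2\mu^2.\tag{16}$$

**Step 4: the length of $g$.** Order the times $s_j$ with $j$ principal. For each of them, let $s_j^+$ be the next one and let $T_j^+$ be the corresponding target. For the last one, put $s_j^+=1$ and $T_j^+=Z(1)$. By (11), this last target is met exactly.

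By Step 2,

$$T_j^+-T_j=\varepsilon_j\circ\gamma+\sum_i\varepsilon_i\circ\gamma+O(\sigma),$$

where the sum is over the resolved, nonprincipal $i$ whose intervals lie between $s_j$ and $s_j^+$. By (16), $\|T_j^+-T_j-\varepsilon_j\circ\gamma\|\le C\mu^2$.

Thus Lemma 4(ii) applies on $[s_j,s_j^+]$ with $\varepsilon=\varepsilon_j$ and $\eta=C\mu^{1+1/(2m)}$. It gives

$$\text{excess of }g\text{ on }[s_j,s_j^+]\ \ge\ \varepsilon_je-C\mu^{1+1/(2m)}.\tag{17}$$

Sum over the principal indices, using (16) and the nonnegativity of excess:

$$\ell_g\ge L_2-C\mu^{1+1/(2m)}\log(1/\mu)\ge L_2-C\mu^{1+1/(3m)}.\tag{18}$$

**Step 5: conclusion.** By (12) and (18), $\mathcal E\le C\mu^{1+1/(3m)}$. Letting $\mu\downarrow4\mathcal E$ gives

$$\mathcal E\le C\,\mathcal E^{1+1/(3m)} .$$

The constant does not depend on $S$ or $j_0$, and $0\le\mathcal E\le C2^{-j_0}$. So $\mathcal E=0$ when $j_0$ is large.

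We may now let $\mu\to0$ in (18). Together with (12), this gives $\ell_g^2=\int|\dot g|^2=L_2^2$, so $g$ has constant speed $L_2$. The path $(h,g)$ has constant speed and energy $L^2$. Its length is therefore $L$, and the candidate is shortest.

Finally, fix $j\in S$. It is principal for all small $\mu$. The total excess of $g$ is $e\sum_{i\in S}\varepsilon_i$. So (16) and the bounds (17) for all principal indices show that the excess on $[s_j,s_j^+]$ tends to $\varepsilon_je$ as $\mu\to0$.

Pass to a subsequence along which $s_j$ and $s_j^+$ converge. On the limiting interval, $V=0$ at both ends, $\Delta z=\varepsilon_j\circ\gamma$, and the excess is $\varepsilon_je$. Lemma 4(i) gives the turn. ∎

### 5.3 Placing the blocks

Let $F\subset[0,1]$ be nonempty, closed and nowhere dense. Choose a sequence $(p_i)$ in $F$ that has every point of $F$ as a cluster point. Inductively choose disjoint nondegenerate closed intervals

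$$I_i\subset(0,1)\setminus F,\qquad I_i\subset(p_i-1/i,\ p_i+1/i).$$

This is possible because $F$ is nowhere dense and the earlier intervals are at positive distance from $F$. Choose $j_0\le j_1<j_2<\cdots$ so that block $j_i$ fits inside $I_i$, and place it there. With $S=\{j_1,j_2,\dots\}$, the blocks accumulate exactly at $F$.

By Proposition 5 and Lemma 1, the lift $\Gamma$ of the candidate is a constant-speed minimizer in $\mathbb G$. Off $F$ the blocks are locally finite, so $\Gamma$ is $C^1$ there. Every neighbourhood of a point of $F$ contains a whole turn, along which $\dot g$ varies by at least a fixed $c>0$. This proves assertion 1.

Every constant-speed minimizer with the same endpoints contains an $\varepsilon_j$-turn for each $j\in S$. Its control varies by at least $c$ on a time interval of length at most $2\varepsilon_j$. Since $S$ is infinite, the control has no continuous representative on $[0,1]$. This proves assertion 2.

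For the last assertion, choose the indices so that $r_{j_{i+1}}\le\varepsilon_{j_i}$. Place the blocks consecutively, without gaps, so that they accumulate at $s=1/2$ from the left. The $i$-th turn then lies within $C\varepsilon_{j_i}$ of $1/2$. The horizontal component $\delta_0V_{k_0}$ vanishes at $1/2$ and at the ends of this turn. Inside the turn it reaches size $c\,\varepsilon_{j_i}$. So its left difference quotients at $1/2$ have no limit. Theorem A is proved. ∎

## 6. Proof of Theorem B

We use hidden variables again, now without any need for estimates.

### Definable relations

Call a relation among real numbers *definable* if it is the projection of the solution set of finitely many polynomial equations with integer coefficients and equations $B=\exp C$. Here $B$ and $C$ are complex unknowns, regarded as pairs of real unknowns.

Definable relations are closed under finite unions and intersections: give each exponential equation fresh unknowns, and use products and sums of squares. Weak inequalities are definable using squares. The numbers $\pi$ and $\log4$ are definable, and so is integrality, by $\exp(2\pi\mathrm ip)=1$. By the Davis–Putnam–Robinson–Matiyasevich theorem, every recursively enumerable relation on the integers is Diophantine [Ma], hence definable.

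**Lemma 6.** *Let $E(\theta,p,q)$ be a definable relation that holds only for integers $1\le p<q$. There is a problem of the form in Theorem B that has an optimal control from $(\theta,0,\dots,0)$ if and only if there is an infinite sequence $1=p_0<p_1<\cdots$ with $E(\theta,p_i,p_{i+1})$ for all $i$.*

*Proof.* Include $p\ge1$ and $q\ge p+1$ among the polynomial conditions defining $E$. Let $Y$ be a vector with first coordinate $w$. Where $w\ne0$, its other coordinates divided by $w$ are hidden variables. They are:

* $p,q$, the auxiliary unknowns in the definition of $E$, and $A,\alpha,\beta$, all required to have derivative zero;
* real variables $a,y$;
* complex variables $\zeta,U$ for each equation $B=\exp C$.

Impose the polynomial equations of $E$, together with

$$q\alpha=p\beta=1,\qquad a^2=(t-\alpha)(\beta-t),\qquad w=Aa^4,\qquad(\beta-\alpha)(y+1)=3(t-\alpha).$$

For each exponential equation, impose

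$$\dot\zeta=C\zeta\,\dot y,\qquad\zeta=1+(B-1)y+y(y-1)U .$$

Multiplying all these equations by a high power of $w$ gives a polynomial system $\tilde P(\theta,t,Y,\dot Y)=0$ with integer coefficients. It holds automatically when $w=0$.

Suppose $Y\in C^1[0,1]$ solves this system. On a component of $\{w\ne0\}$ we have $\alpha<t<\beta$ and $w=A(t-\alpha)^2(\beta-t)^2$. So the component is exactly $(1/q,1/p)$. On it $y$ runs from $-1$ to $2$, and evaluating $\zeta$ at $y=0$ and $y=1$ gives $B=\exp C$. Hence $E(\theta,p,q)$ holds.

Conversely, suppose $E(\theta,p,q)$ holds. Taking $a>0$ and $\zeta=\exp(Cy)$ gives a solution on $(1/q,1/p)$, with $U$ an entire function of $y$. Both $Y$ and $\dot Y$ vanish at the ends. For small $A>0$ we have $|\dot Y|,|\ddot Y|\le1/3$.

Now take the state $(\theta,t,v_1,v_2,Y,\dot Y)$, with dynamics

$$\dot\theta=0,\qquad\dot t=1,\qquad\dot v_1=u_1,\qquad\dot v_2=u_2,\qquad\ddot Y=(u_3,u_4,\dots),\qquad|u_i|\le1 .$$

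The running cost is $1-u_1^2+\Pi$, where

$$\Pi=|\tilde P|^2+(v_1^2+v_2^2-w^2)^2 .$$

The infimum is $0$: take $Y=0$ and $v_2=0$, and let $u_1=\pm1$ oscillate rapidly.

Suppose the infimum is attained. Then $\tilde P=0$, $v_1^2+v_2^2=w^2$, and $|\dot v_1|=1$ almost everywhere. A Lipschitz function has derivative zero almost everywhere on its zero set. So $v_1\ne0$, and hence $w\ne0$, almost everywhere. Thus $(0,1)$ is covered, up to a null set, by disjoint intervals $(1/q,1/p)$ with $E(\theta,p,q)$. Their endpoints give the required sequence.

Conversely, given the sequence, join the solutions on the intervals $(1/p_{i+1},1/p_i)$. This gives an admissible $Y$ with $w>0$ off a countable closed set. Divide $\{w>0\}$ into countably many intervals, so short that the tents of slopes $\pm1$ over them lie below $w/2$. Let $v_1$ be the sum of these tents, and let $v_2=\sqrt{w^2-v_1^2}$. Then

$$|\dot v_2|\le\frac{1/3+1/2}{\sqrt3/2}<1.$$

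So this trajectory is admissible, and its cost is $0$. ∎

### Encoding trees

Enumerate the finite sequences of natural numbers computably by the positive integers, so that the empty sequence has label $1$ and every sequence precedes its extensions. We use two classical facts.

* In the space of trees on $\mathbb N$, the trees with an infinite branch form a non-Borel set [Ke, Theorem 27.1].
* In a standard effective enumeration $T_1,T_2,\dots$ of the primitive recursive trees, the indices of the trees with an infinite branch form a $\Sigma^1_1$-complete set (Kleene; see [Ro, Chapter 16]).

For integers $1\le p<q$, let $E(\theta,p,q)$ hold in either of two cases:

* $0\le\theta\le1/3$ and $\cos(\pi\,4^{q^2+p}\,\theta)\le0$;
* $\theta$ is a positive integer, and $q$ is a child of $p$ in $T_\theta$.

This relation is definable. Take the problem given by Lemma 6. By the second case, $\Theta\cap\mathbb N$ is $\Sigma^1_1$-complete.

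For an arbitrary tree $T$, put

$$\theta_T=\sum 4^{-(q^2+p)},$$

where the sum is over the pairs such that $q$ is a child of $p$ in $T$. The map $T\mapsto\theta_T$ is continuous, with values in $[0,1/3]$.

The integers $q^2+p$ with $1\le p<q$ are distinct. Hence, modulo $4$, the number $4^{q^2+p}\theta_T$ lies in $[1,4/3]$ if $q$ is a child of $p$ in $T$, and in $[0,1/3]$ otherwise. So $E(\theta_T,p,q)$ holds exactly when $q$ is a child of $p$ in $T$. By Lemma 6, $\theta_T\in\Theta$ if and only if $T$ has an infinite branch. Therefore $\Theta$ is not Borel. ∎
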